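\documentclass[onecolumn,amsmath,amssymb]{revtex4}
\usepackage[utf8]{inputenc}
\usepackage{amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\lessapprox}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Schr\"odinger--Newton--Hooke system in higher dimensions:\\ Collapse of arbitrarily small data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schr\"odinger--Newton--Hooke (SNH) system is the nonrelativistic counterpart of a self-gravitating scalar field in anti-de Sitter (AdS) spacetime. We prove that in every sufficiently high dimension its vacuum is unstable to collapse. There is an open set of radial profiles $f$, containing finite combinations of linear eigenmodes, such that for all small $\ep$ the solution with data $\ep f$ blows up in finite time. Its lifespan is asymptotic to $\tau_*/\ep^2$, where $\tau_*$ is the lifespan of the resonant system, which we show to be finite. Thus the scenario conjectured for AdS by Bizo\'n and Rostworowski holds for the SNH system, with data small in every Sobolev norm. The proof combines a stable cascade, which can be computed for large $d$, with an a priori bound obeyed by every radial solution that does not collapse.
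\end{abstract}

\maketitle

\section{Introduction}
Our subject is the Cauchy problem for
\begin{equation}\label{eqn:SNH}
i\partial_t\psi=-\Delta\psi+|x|^2\psi+V\psi,\qquad \Delta V=|\psi|^2,\qquad x\in\mathbb R^d,
\end{equation}
with $V$ vanishing at infinity. Setting $H=-\Delta+|x|^2$, $\cN(f_1,f_2,f_3)=f_1(-\Delta)^{-1}(\bar f_2f_3)$ and $\cN(f)=\cN(f,f,f)$, it reads $i\partial_t\psi=H\psi-\cN(\psi)$. This Schr\"odinger--Newton--Hooke (SNH) equation is energy supercritical for $d\geq7$.

Equation \eqref{eqn:SNH} was obtained in \cite{Biz18} as a nonrelativistic limit of scalar perturbations of anti-de Sitter (AdS) spacetime. Bizo\'n and Rostworowski \cite{Biz11} conjectured that a large class of AdS perturbations of size $\ep$ collapse after a time of order $\ep^{-2}$. Later numerics \cite{Biz15} tied the collapse to a singularity of the resonant system, at which the analyticity radius of the spectrum vanishes. For SNH the resonant system is
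\begin{equation}\label{eqn:res}
\partial_\tau a=iN(a),\qquad N(a)=\frac2\pi\int_0^{\pi/2}e^{itH}\cN(e^{-itH}a)\,dt .
\end{equation}
Whether supercritical SNH has an analogous instability is the question that motivated Ficek's study of its stationary states \cite{Fic21,Fic22}.

Moschidis \cite{Mos20,Mos23} proved the AdS instability for null dust and massless Vlasov matter, with smallness measured in a scale-invariant norm. Weakly turbulent growth of norms is known for waves on Schwarzschild--AdS \cite{Keh26}, for the cubic Schr\"odinger equation on the torus \cite{Col10} (see also the announcement \cite{Che26}), and in a harmonic trap with an added time-dependent potential \cite{Cha23}. Finite-time cascades have been found in specially constructed resonant systems \cite{Bia24,Bia26}, and delayed collapse in a trap has been seen numerically \cite{Bia17}. Virial criteria for blow-up do not apply to small smooth data. We know of no earlier proof that such data can collapse in a harmonic trap.

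Let $\Sigma$ be the space of radial $f$ with $H^{s_d/2}f\in L^2$, where $s_d=d/2-1+2\sqrt d$. Since $s_d>d/2$, the usual product estimates show that Eqs.\ \eqref{eqn:SNH} and \eqref{eqn:res} are locally well posed in $\Sigma$. They also show that a solution of Eq.\ \eqref{eqn:SNH} continues, keeping any additional regularity, as long as it is bounded.

\begin{theorem}
There is $d_0$ such that for every $d\geq d_0$ there is a nonempty open set $\mathcal O\subset\Sigma$ with the following properties. For each $f\in\mathcal O$ the solution of Eq.\ \eqref{eqn:res} with $a(0)=f$ has a finite lifespan $\tau_*$. For all sufficiently small $\ep>0$ the solution of Eq.\ \eqref{eqn:SNH} with $\psi(0)=\ep f$ has a finite lifespan $T_\ep$, and
\[
\limsup_{t\to T_\ep}\|\psi(t)\|_{L^\infty}=\infty,\qquad \lim_{\ep\to0}\ep^2T_\ep=\tau_* .
\]
\end{theorem}

Being open, $\mathcal O$ contains finite combinations of eigenfunctions of $H$. Hence every neighbourhood of zero in the Schwartz space contains collapsing data. We do not compute $d_0$.

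The mechanism is the following. Random vectors in high dimension are almost orthogonal. As a result, the dominant resonance merges two waves into one with the help of a third wave of much lower frequency. Under this interaction a spectrum $E^{1/2+i\kappa}e^{-\rho E}$ keeps its shape while $\rho$ moves along a straight line. This realises the picture of \cite{Biz15}. We follow the motion through arbitrarily many scales and then, for a truncated equation, past $\re\rho=0$. The wave obtained in this way is too steep to be part of a regular solution. The use of $1/d$ as a small parameter is familiar from general relativity \cite{Emp13}.

Section \ref{sec:res} justifies the resonant approximation and evaluates it for large $d$. Section \ref{sec:lin} treats the linearised cascade and Section \ref{sec:cascade} the nonlinear one. In Section \ref{sec:collapse} we deduce the collapse, and Section \ref{sec:summary} lists what remains open.

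Throughout, $r=|x|$ and
\[
D=d/2,\qquad \delta=d^{-1/2},\qquad \ell=\ln(1/\delta),\qquad \eta=1/\ell .
\]
Constants $c,C>0$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, do not depend on $d$ unless marked with a subscript. We write $P\la Q$ for $P\leq\ell^CQ$. The dimension is large and is fixed before $\ep$ is sent to zero.

\section{Resonant approximation}\label{sec:res}
\subsection{Norms}
The radial eigenfunctions of $H$ are $e_n=e^{-r^2/2}L_n^{(D-1)}(r^2)/L_n^{(D-1)}(0)$. They have eigenvalues $\omega_n=d+4n$ and satisfy $\int e_n^2r^{d-1}dr\asymp_d\omega_n^{1-D}$. We identify $4\sum a_ne_n$ with the step function $a(E)$ equal to $a_n$ on $[\omega_n,\omega_n+4)$ and to zero for $E<d$. If $\cN(e_{n_1},e_{n_2},e_{n_3})=\sum_nP_{nn_1n_2n_3}e_n$, then
\[
N(a)_n=16\sum_{n_1-n_2+n_3=n}P_{nn_1n_2n_3}\,a_{n_1}\bar a_{n_2}a_{n_3}.
\]
On other functions of $E$ we let $N$ act through their averages over the cells. Given a scale $L>0$ we put
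\[
\|a\|^2=\int_0^\infty|a(E)|^2\,\varpi(LE)^2m(E)^2\,\frac{dE}E,\qquad \varpi(X)=\max(X^{\eta-1/2},X^{1/2}).
\]
Two kinds of weights $m$ will be used:
\begin{itemize}
\item[(a)] $m=(1+\delta\sigma E)^{1/\delta}$ with $L/8\leq\sigma\leq L$. The norm is then equivalent to that of $\Sigma$.
\item[(b)] $m=e^{\sigma\min(E,4\Lambda)}$ with $\Lambda=1/L$ and $|\sigma|\Lambda\leq\ell^9$. Here all arguments of $\cN$ and $N$ are supported in $E\leq\Lambda$.
\end{itemize}
In both cases
\begin{equation}\label{eqn:m}
|Em'(E)|\leq m(E)/\delta,\qquad m(E_1+E_2+E_3)\leq m(E_1)m(E_2)m(E_3),
\end{equation}
where in case (b) the second inequality is needed only for $E_1+E_2+E_3\leq4\Lambda$. We denote by $E_-\leq E_m\leq E_+$ the numbers $E_1,E_2,E_3$ in increasing order.

\subsection{Averaging}
We need an averaging estimate that is uniform in $L$ and loses only a power of $d$. Consider
\begin{equation}\label{eqn:chi}
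i\partial_t\psi=H\psi-\chi(H)\cN(\psi),
\end{equation}
where $\chi=1$ in case (a), while in case (b) $0\leq\chi\leq1$ and $\chi$ vanishes above $\Lambda$. For complex $|x|<1$ let
\[
G_x=(1-|x|)^D\sum_n\frac{(D)_n}{n!}x^ne_n=\Big(\frac{1-|x|}{1-x}\Big)^De^{-\beta r^2},\qquad
\beta=\frac{1+x}{2(1-x)},\qquad E_x=d\,\frac{1+|x|}{1-|x|}.
\]

\begin{lemma}\label{lem:av}
If $\|\psi(0)\|\leq b\leq d^{-C}$, the solution of Eq.\ \eqref{eqn:chi} exists on $[0,\pi/2]$, and $a(t)=e^{itH}\psi(t)$ satisfies
\[
\|a(t)-a(0)\|\leq d^Cb^3,\qquad \big\|a(\tfrac\pi2)-a(0)-\tfrac{i\pi}2\chi N(a(0))\big\|\leq d^Cb^5 .
\]
Moreover $\cN(\psi(t))=\int G_x\,d\mu_t(x)$, where $M(t)=\int m(E_x)E_x^{-1}d|\mu_t|$ obeys $\int_0^{\pi/2}M\,dt\leq d^Cb^3$. In case (b), also $M\leq d^C\Lambda b^3$ and $\mu_t$ is supported in $E_x\leq4\Lambda$.
\end{lemma}

\textit{Step 1.} We collect the properties of $G_x$. With $B=E_x/2d$ and $\gamma=(1-|x|)/|1-x|$ we have
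\begin{gather}
\re\beta=B\gamma^2,\qquad B\gamma=\tfrac12\big(|\beta+\tfrac12|+|\beta-\tfrac12|\big),\qquad \gamma\asymp(1+B|\arg x|)^{-1},\label{eqn:G1}\\
e^{-itH}G_x=e^{-idt}G_{xe^{-4it}},\qquad |G_x|=\gamma^De^{-\gamma^2Br^2}\leq\gamma^{D/2}e^{-\min(E_xr^2/2d,\,D/4)}.\label{eqn:G2}
\end{gather}
The moduli $\pi_n$ of the coefficients of $G_x$ form a probability distribution with
\[
\sum\pi_ne^{-t\omega_n}=(\cosh2t+2B\sinh2t)^{-D}.
\]
Under it $\omega_n$ has mean $E_x$ and standard deviation $O(\delta E_x)$, and the moments of $\omega_n/E_x$ of orders $\pm3/\delta$ are $O(1)$. For the positive moment use $y^k\leq e^{k(y-1)}$. For the negative one, bound the right side by the Laplace transform $(1+4Bt)^{-D}$ of a gamma law. Since also $\pi_n\lesssim\int\gamma^Dd(\arg x)\lesssim1/B$, we get
\begin{equation}\label{eqn:Gnorm}
\sum\pi_nm(\omega_n)\lesssim m(E_x),\qquad \|G_x\|\leq d^C\varpi(LE_x)m(E_x)/E_x .
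\end{equation}

Split the indices into bands $n_0\leq n\leq(1+\delta)n_0$. A dyadic interval of frequencies meets $\la1/\delta$ bands. For a given band take $|x|=(n_0+1)/(n_0+D)$, so that $E_x=\omega_{n_0}(1+O(1/d))$. Then $\pi_n$ is largest at $n_0$, so $\pi_{n_0}\gtrsim1/\delta E_x$ by Chebyshev's inequality. In the band $\pi_{n+1}/\pi_n\geq1-\delta D/(n_0+D)$, so the same lower bound holds throughout it. By Fourier series, any $f$ supported in the band is
\begin{equation}\label{eqn:band}
f=\int_{-\pi}^\pi F(\theta)G_{|x|e^{i\theta}}\,d\theta,\qquad \|F\|_{L^2}\lesssim\delta E_x^{3/2}\|f\|_{L^2(dE/E)} .
\end{equation}
Taking $n_0=n$ and using Eq.\ \eqref{eqn:G2} we find in particular
\begin{equation}\label{eqn:en}
|e_n|\leq d^Ce^{-\min(\omega_nr^2/2d,\,D/4)}.
\end{equation}

\textit{Step 2.} We have $(-\Delta)^{-1}e^{-\beta r^2}=(4\beta)^{-1}\int_0^1s^{D-2}e^{-s\beta r^2}ds$. Hence $\cN(G_{x_1},G_{x_2},G_{x_3})$ is an integral over $s$ of the functions $G_{x_0}$ with $\beta_0=\beta_1+s(\bar\beta_2+\beta_3)$. The coefficient has modulus at most $W^{D-2}/|\bar\beta_2+\beta_3|$, where $W=s\gamma_1\gamma_2\gamma_3/\gamma_0$. Indeed, with $(s_1,s_2,s_3)=(1,s,s)$, Eq.\ \eqref{eqn:G1} gives
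\[
B_0\gamma_0^2=\sum s_iB_i\gamma_i^2,\qquad B_0\gamma_0\leq\sum s_iB_i\gamma_i ,
\]
so that $\gamma_0\geq\min\gamma_i$ and $W\leq s$. The first relation and the Cauchy--Schwarz inequality also give
\begin{equation}\label{eqn:B0}
W^2\leq B_0/(B_1+B_2+B_3)\leq1 .
\end{equation}

Let $j$ maximise $B_j\gamma_j$. Then $\gamma_0\geq s\gamma_j/3$, so $\gamma_i\geq W/3$ for $i\neq j$. If $j\neq+$, then also $\gamma_j\geq\gamma_+\geq W/3$. If $j=+$, then $\gamma_0\geq sB_m\gamma_m^2/3B_+\gamma_+$. In either case
\[
\gamma_-,\gamma_m\gtrsim W,\qquad B_+\gamma_+^2\gtrsim W^3B_m,\qquad \re(\bar\beta_2+\beta_3)\gtrsim W^3B_m .
\]
With $\theta_i=|\arg x_i|$, the coefficient is therefore at most
\begin{equation}\label{eqn:coef}
CW^{D/2}B_m^{-1}(1+B_-\theta_-)^{-2}(1+B_m\theta_m)^{-2}(1+\sqrt{B_+B_m}\,\theta_+)^{-2}.
\end{equation}

\textit{Step 3.} Let each $f_i$ lie in one band, at frequency $E_i$. Equation \eqref{eqn:band} and Step 2 represent $\cN(e^{-itH}f_1,e^{-itH}f_2,e^{-itH}f_3)$ by a measure in $x$. We estimate its total variation with the weight $\varpi(LE_x)m(E_x)/E_x$. By Eqs.\ \eqref{eqn:m} and \eqref{eqn:B0}, the factor $W^{D/2}$ lets us replace this weight by $\varpi(LE_+)\prod m(E_i)/E_+$. By Eq.\ \eqref{eqn:coef} the variation is at most
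\[
d^C\,\varpi(LE_+)\prod m(E_i)\;\frac{(\tilde F_-\tilde F_m\tilde F_+)(4t)}{E_-E_m^{5/2}E_+^{3/2}},
\]
where $\tilde F_-,\tilde F_m,\tilde F_+$ are averages of $|F_-|,|F_m|,|F_+|$ at the scales $1/B_-$, $1/B_m$, $(B_+B_m)^{-1/2}$. Place $\tilde F_-$ in $L^\infty$, at the cost $B_-^{1/2}$, and the other two in $L^2$. The integral over a period is then at most
\begin{equation}\label{eqn:bandest}
d^C\|f_1\|\|f_2\|\|f_3\|\big/\varpi(LE_-)\varpi(LE_m).
\end{equation}
Placing all three in $L^\infty$ bounds the supremum in $t$ by $E_+$ times the same quantity.

This argument and Eq.\ \eqref{eqn:Gnorm} tolerate an extra weight $\min(E/E',E'/E)$. So the part of the output in a band at $E'$ has norm in $L^1_t$ at most \eqref{eqn:bandest} times $\min(E_+/E',E'/E_+)$.

\textit{Step 4.} Write each band component of $a(t)$ as its initial value plus the integral of its derivative. By Minkowski's inequality, Step 3 applies to time-dependent $f_i$, with $\|f_i\|$ replaced by $\|f_i(0)\|+\int\|\partial_tf_i\|dt$. Let $\|a\|_*$ be the $\ell^2$ sum of these quantities over the bands. Since $1/\varpi$ is summable over dyadic scales, Eq.\ \eqref{eqn:chi} gives $\|a-a(0)\|_*\leq d^C\|a\|_*^3$. By continuity $\|a\|_*\leq2b$. Replacing $a(t)$ by $a(0)$ in the nonlinearity costs $d^Cb^5$ and produces $N$. The bounds on $M$ follow by summing \eqref{eqn:bandest}, which for the weight $m/E$ carries the additional factor $1/\varpi(LE_+)$. \qed

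\subsection{Interaction coefficients}
At high frequency $N$ becomes a Hartree version of the continuous resonant operator of \cite{Fao16},
\[
N^c(a)(E)=\iint p\;a(E_1)\bar a(E_2)a(E_3)\,dE_1dE_2,\qquad E_3=E-E_1+E_2>0 .
\]
To define $p$, take independent vectors $\mathbf k_i$, uniform on the spheres $|\mathbf k_i|^2=E_i$, and let $\mathbf k=\mathbf k_3-\mathbf k_2$. Then $p/4$ is the density of $|\mathbf k_1+\mathbf k|^2$ at $E$, weighted by $|\mathbf k|^{-2}$. Let $\mu_1,\mu_2$ be the cosines of the angles $(\mathbf k_1,\mathbf k)$ and $(\mathbf k_2,\mathbf k_3)$. Each has density $c_d(1-\mu^2)^{(d-3)/2}$, with $c_d^2=d/2\pi+O(1)$. Thus
\begin{equation}\label{eqn:p}
p=2c_d^2\int_{-1}^1\frac{Z^{(d-3)/2}\,d\mu_2}{\sqrt{E_1}\,|\mathbf k|^3},\qquad Z=(1-\mu_1^2)_+(1-\mu_2^2),\qquad
\sqrt{E_2E_3}\,\mu_2-\sqrt{E_1}\,|\mathbf k|\,\mu_1=E_2 .
\end{equation}

Put $S=E_1E_2+E_2E_3+E_1E_3$. The last relation gives $\mu_1^2+\mu_2^2\geq E_2^2/2S$. The law of sines gives $1-\mu_1^2\leq E/E_1$ and $1-\mu_2^2\leq2(E+E_1)/E_3$, whence $Z\lesssim E/(E+E_2)$. Together these imply $Z\leq(1+E_2^2/E^2)^{-c}$. Moreover, $|\mathbf k|^2\gtrsim(E_2+E_3)Z$ and
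\[
\int Z^{cd}d\mu_2\lesssim\delta\min\big(1,\sqrt{E_1(E_2+E_3)/E_2E_3}\big).
\]
Distributing the power of $Z$ among these bounds, and using $E_2(E_2+E_3)\geq E_-E_m$, we obtain
\begin{equation}\label{eqn:pbound}
p\lesssim\frac{e^{-cE_2^2/\delta^2S}\,(1+E_2^2/E^2)^{-cd}}{\delta\sqrt S\,(E_2+E_3)}\lesssim\frac{e^{-c'E_2^2/\delta^2S}\,(1+E_2^2/E^2)^{-cd}}{E_-E_m}.
\end{equation}

We call the set where $E_1,E_3\geq\delta^{1/4}E$ and $E_2\leq\ell\delta\sqrt{E_1E_3}$ the \emph{main region}. In it set $E_1=xE$ and $E_2=\delta\zeta\sqrt{x(1-x)}\,E$. Values $|\mu_2|>\ell\delta$ are negligible in Eq.\ \eqref{eqn:p}. For the other values $\mu_1/\delta=-\zeta+O(\delta^{1/3})$. Hence
\begin{equation}\label{eqn:pmain}
p\,dE_1dE_2=\sqrt{2/\pi}\,\big(e^{-\zeta^2/2}+O(\delta^c)\big)\frac{d\zeta\,dx}{1-x}.
\end{equation}
The same holds if $x$ is defined by $E_3=(1-x)E$ instead. Outside the main region, either $\min(E_1,E_3)<\delta^{1/4}E$ or $E_2^2/\delta^2S\gtrsim\ell^2$.

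Let $\Upsilon=1+\min(LE,1/\delta)$ and $\|a\|'=\sup_j\|a\one_{[2^j,2^{j+1}]}\|+\|\min(1,LE)^{1/4}a\|$. Note that $\|a\|'\leq2\|a\|$.

\begin{lemma}\label{lem:N}
We have $\|\Upsilon^{-1/2}N^c(a_1,a_2,a_3)\|\lesssim\delta^{1/2}\prod\|a_i\|'$. As $L\to0$ at fixed $d$, the same holds for $N$, up to $o(1)\prod\|a_i\|$. If two of the arguments, as functions of $LE$, range over a compact set and the third is bounded, then $\|N-N^c\|\to0$ uniformly.
\end{lemma}

\textit{Step 1.} By Eq.\ \eqref{eqn:m}, $m(E)\leq(1+2E_2/E)^{1/\delta}\prod m(E_i)$. The last factor in the numerator of Eq.\ \eqref{eqn:pbound} absorbs this loss, as well as any fixed power of $E_+/E\asymp1+E_2/E$. Suppose that the $a_i$ are supported in dyadic blocks. By Young's inequality, the block of the output at $E\lesssim E_+$ has norm
\begin{equation}\label{eqn:block}
\lesssim\frac E{E_+}\,e^{-c(E_2/\delta E_+)^2}\frac{\|a_1\|\|a_2\|\|a_3\|}{\varpi(LE_-)\varpi(LE_m)} .
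\end{equation}
If $E_2=E_+$, the exponential is at most $e^{-cd}$. Otherwise, summation over $E_2$ gives the factor
\[
\min(1,\delta LE_+)^{1/2-\eta}\lesssim\delta^{1/2}\Upsilon(E_+)^{1/2}\min(1,LE_+)^{1/4}.
\]
Only the largest block norms of the two lower inputs are used. This proves the bound for $N^c$.

\textit{Step 2.} Here constants may depend on $d$. The classical bounds for Laguerre functions \cite[Lemma 1.5.3]{Tha93} give, with $k=\sqrt{\omega_n}$,
\[
|e_n|\lesssim_d(1+kr)^{1-D},\qquad \int_0^Re_n^2r^{d-1}dr\lesssim_dk^{1-d}R .
\]
Order four resonant modes $e_{(i)}$ so that $k_1\geq\dots\geq k_4$; then $k_1\asymp k_2$. If the first two are paired in the Hartree integral, we use $|(-\Delta)^{-1}(e_{(3)}e_{(4)})|\lesssim_dk_3^{-2}(1+k_3r)^{-2}$ and get the bound $k_1^{1-d}k_3^{-3}$. Otherwise we use that $r^{-3}(-\Delta)^{-1}r$ is bounded on radial $L^2$, by Schur's test. Up to exchanging the first two modes, this gives the bound $\|r^3e_{(1)}e_{(3)}\|_{L^2}\|e_{(2)}/r\|_{L^2}\lesssim_dk_1^{3/2-d}k_3^{-7/2}$. Dividing by the squared norm of the output mode,
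\[
|P|\lesssim_d(E/E_+)^{D-3}E_+^{-1/4}E_m^{-7/4}.
\]
So $N$ obeys Eq.\ \eqref{eqn:block} with $C_d(E_m/E_+)^{1/4}$ in place of the exponential. Up to an arbitrarily small trilinear norm, we may therefore confine $LE$ and all $LE_i$ to a compact subset of $(0,\infty)$. The same holds for $N^c$.

By the Mehler--Heine formula, $e_n(r/k)$ tends locally uniformly to the spherical mean of a plane wave with unit wave vector. Dominated convergence and Fourier inversion give $P=p+o(L^2)$ on the compact set. Step 1 now applies to $N$. When two arguments are fixed, the kernel of the resulting linear operator is a Riemann sum, and it converges in the Hilbert--Schmidt norm. \qed

We fix $L_0(d)$ so small that, for $L\leq L_0$, all such discretisation errors below have relative size at most $\delta^9$.

\subsection{Power-law spectra}
For $|\kappa|\leq2\eta$ and complex $\lambda,\rho$ let
\[
g=\lambda E^{1/2+i\kappa}e^{-\rho E},\qquad b=|\lambda|L^{-1/2}.
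\]
In all our uses $\|g\|'\lesssim b$ and $\|g\|\la b$. Put $\alpha=3/4+i\kappa/2$. Let $\langle\cdot\rangle$ denote integration against the complex measure
\[
\zeta^{1/2-i\kappa}e^{-\zeta^2/2}(x(1-x))^{\alpha-1}d\zeta\,dx,\qquad \zeta>0,\quad 0<x<1,
\]
normalised to total mass one. Define
\[
\cA h(E)=\langle h(xE)\rangle,\qquad \cB h(E)=\big\langle h\big(\delta\zeta\sqrt{x(1-x)}\,E\big)\big\rangle ,
\]
and write $\cA E^q=M(q)E^q$ and $\cB E^q=\delta^qK(q)E^q$. By symmetry $M(1)=1/2$.

\begin{lemma}\label{lem:g}
There is a number $v=v(\lambda,\kappa)$, with $|v|\asymp\delta^{1/2}|\lambda|^2$ and $\arg v=\pi/2+\kappa\ell+O(\eta)$, for which the following hold.

(i) If $\re\rho>0$ and $X=E\re\rho$, then $iN^c(g)=vEg\,[1-2\delta K(1)X+O(\delta^{1+c}(X+X^2))]$.

(ii) In case (b) with $\sigma=\re\rho$, and with $g$ cut off at $\Lambda$, we have $|iN^c(g)-vEg|\la\delta|vEg|$ for $E\leq\Lambda$.

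(iii) Take either the setting of (ii) with $E_*=\Lambda$, or case (a) with $\sigma=\re\rho/2$ and $E_*=3\ell^2/L$. Let $h$ be supported in $E\leq E_*$. On $E\leq E_*$, the part of $iN^c(g+gh)$ linear in $h$ equals $vEg\,(2\cA h+\cB\bar h)$, up to an error of norm $O(\delta^c|v|L^{-1}\|gh\|)$.
\end{lemma}

\begin{proof}
For $\rho=0$ the integral converges by Eq.\ \eqref{eqn:pbound}, and homogeneity gives $iN^c(g)=vEg$. This defines $v$. For general $\rho$ the integrand acquires the factor $e^{-\rho E}e^{-2E_2\re\rho}$. Dyadic summation of Eq.\ \eqref{eqn:pbound} gives
\[
\iint p\,(E_1E_2E_3)^{1/2}(E_2/E)^j\,dE_1dE_2\lesssim\delta^{j+1/2}E^{3/2},\qquad j=0,1,2,
\]
with an extra factor $\delta^c$ outside the main region. Inside it we use Eq.\ \eqref{eqn:pmain} and symmetrise under $x\to1-x$. The factor $\delta^{1/2-i\kappa}$ accounts for the modulus and phase of $v$, and Taylor's formula gives (i).

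In (ii) we have $E_2|\re\rho|\la E_2/\sqrt S$, so $e^{-2E_2\re\rho}$ can be replaced by one with relative error $\la\delta$. The cutoff removes only interactions with $E_2>E$ or $\min(E_1,E_3)<E_2$. By Eq.\ \eqref{eqn:pbound} these contribute $O(\delta^2E^{3/2})$ to the integral with $j=0$.

In (iii), Eq.\ \eqref{eqn:block} and the description of the complement of the main region bound its contribution by $\delta^{1/2+c}b^2\|gh\|$. In the main region all $E_i\leq E$ and $e^{-2E_2\re\rho}=1+O(\delta^{1/2})$. The dilation $h\mapsto h(tE)$, $t\leq1$, increases $\|gh\|$ on $E\leq E_*$ by at most $Ct^{-\eta}$. Equation \eqref{eqn:pmain} and Minkowski's inequality finish the proof.
\end{proof}

Thus $g$ nearly solves the resonant system when $\rho'=-v$. The analyticity radius $\re\rho$ shrinks if
\begin{equation}\label{eqn:cone}
|\kappa\ell+\pi/2|\leq\theta_0,
\end{equation}
where $\theta_0$ is a small absolute constant. We assume this from now on and put $\hat v=v/\re v$.

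\section{Linearised cascade}\label{sec:lin}
Write $a=g(1+h)$ and use the variables $s=-\ln\re\rho$ and $X=Ee^{-s}$. Lemma \ref{lem:g} leads to the model
\begin{equation}\label{eqn:model}
\partial_sh=\cL h+\hat vX\cB(\bar h\one_{X\leq1})-2\delta\hat vK(1)X^2,\qquad \cL=X\partial_X+\hat vX(2\cA-1).
\end{equation}
The term with $\cB$ acts as a delay: it reads the spectrum left behind about $\ell$ units of time earlier. Let $\cK_\theta$ and $\cZ_\theta$ be the spaces with norms
\[
\|\max(X^\theta,X)e^{-X/2}h\|_{L^2(dX/X)}\qquad\text{and}\qquad\|X^\theta h\|_{L^2(dX/X)},
\]
and set $\cK=\cK_\eta$. In this section norms without a subscript are taken in $\cK$.

By Minkowski's inequality, $\cB$ has norm $O(\delta^{-\theta})$ on $\cZ_\theta$ for $|\theta|\leq1/2$. Likewise $(1+X)^{5/8}\cA$ is bounded on $\cK_\theta$ for $0<\theta\leq1/2$, because $\int x^{-3/4}(1-x)^{-7/8}dx<\infty$. In $\cK_\theta$ we also have
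\begin{equation}\label{eqn:diss}
\re\big((X\partial_X-\hat vX)h,h\big)\leq-\big((\theta+X/2)h,h\big).
\end{equation}
Hence Eq.\ \eqref{eqn:model} is well posed in $\cK$, with growth at most $e^{Cs}$. The same estimate with $e^{-X/2}$ replaced by $e^{-(1/2-s/6)X}$ shows that at $s=1$ the part of the solution in $X\geq\ell^2$ gains a factor $e^{-c\ell^2}$.

\subsection{Dynamics without the delay}
At $\kappa=0$ the binomial series of $(1-x)^{-1/4}$ has positive coefficients. Since $1-2M(q)=2M(1)-2M(q)$, this gives
\begin{equation}\label{eqn:M}
1-2M(q)=(q-1)\sum_{j\geq0}\frac{p_j\alpha_j}{\alpha_j+q},\qquad \alpha_j=j+\tfrac34,\quad p_j>0,\quad\sum p_j=1 .
\end{equation}
For $\re q>-3/4$ the sum has positive real part. So the only zero there is $q=1$, and it is simple.

\begin{lemma}\label{lem:local}
If $\theta_0$ is small and $\|k_0\|_{\cK_{1/2}}\leq1$, then $e^{s\cL}k_0=z\,e^sX+\beta(1-\hat vX)+O(e^{-s/4})$ in $\cK_{1/2}$, with $|z|+|\beta|\lesssim1$.
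\end{lemma}

\textit{Step 1.} We have $\cL X=X$ and $\cL(1-\hat vX)=0$. The operator $X^{1/2}\cA$ is compact on $\cK_{1/2}$, as a norm limit of Hilbert--Schmidt truncations. The explicit semigroup generated by $X\partial_X-\hat vX$ has norm at most $e^{-s/2}$, and composed with $X^{1/2}$ it has norm $O(s^{-1/2})$. By Duhamel's formula, $e^{\cL}$ has essential spectral radius at most $e^{-1/2}$. By Eq.\ \eqref{eqn:diss} it depends continuously in norm on $(\kappa,\hat v)$. It therefore suffices to show that for $\kappa=0$ and $\hat v=1$ the only eigenvalues of $\cL$ with $\re q>-1/2$ are $0$ and $1$, and that they are algebraically simple.

\textit{Step 2.} The eigenvalue equation $(X^{-q}h)'=X^{-q}(1-2\cA)h$ has the solution
\[
h_q=X^q\sum_jc_j\frac{X^j}{j!},\qquad c_j=\prod_{i<j}\big(1-2M(q+i)\big).
\]
If a solution lies in $X^\sigma L^2(dX/X)$ near zero, Hardy's inequality puts it in $X^{\sigma'}L^2$ for every $\sigma'<\sigma+1$, up to a multiple of $X^q$. After subtracting a multiple of $h_q$, a solution therefore lies in all these spaces. For large $\sigma$ the integrated equation is a contraction on any bounded interval, so the difference vanishes.

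Now $M(q+j)=O(j^{-3/4})$. If no factor of $c_j$ vanishes, then $c_j/c_i=\exp O(|j^{1/4}-i^{1/4}|)$. The Poisson distribution concentrates on $j=X+O(\sqrt X)$, so $h_q\sim X^qe^Xc_{\lfloor X\rfloor}$, which is not in $\cK_{1/2}$. Hence $q+j=1$ for some $j$, that is, $q\in\{0,1\}$. A generalised eigenfunction would equal $\partial_qh_q$ modulo $h_q$. Since the zero of $1-2M$ is simple, the coefficients $\partial_qc_j$ are eventually nonzero and obey the same recursion. So this function also grows like $e^{X-o(X)}$. \qed

\subsection{Stability of the delay}
Let $R_\kappa(q)=K(q)/(1-2M(q))$. For small $\kappa$ it is holomorphic and bounded in $|\re q|\leq1/2$, it vanishes at infinity, and $R_\kappa(0)=-1$. The real-linear map
\[
\cT h=(1-2\cA)^{-1}\cB\bar h
\]
is defined on $\cZ_\theta$, $|\theta|\leq1/2$, by the Mellin multiplier $\delta^qR_\kappa(q)$. Its square has the multiplier $\Xi(q)=\delta^{2q}R_\kappa(q)R_{-\kappa}(q)$.

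\begin{lemma}\label{lem:delay}
In the strip $-\eta^4\leq\re q\leq1/4$ the function $1-\Xi$ vanishes only at $q=0$. For $|q|\leq c\eta$ we have $|1-\Xi|\asymp\ell|q|$, and on the left edge of the strip $|1-\Xi|^{-1}\la1$.
\end{lemma}

\begin{proof}
First let $\kappa=0$ and $q=i\omega$, and put $u=\omega^2$. Each number $\alpha_j(\alpha_0+i\omega)/\alpha_0(\alpha_j+i\omega)$ has real part at least one. So Eq.\ \eqref{eqn:M} gives
\[
|1-2M|^2\geq\frac{1+u}{1+16u/9}.
\]
The function $K(q)$ is proportional to $2^{-q/2}\Gamma(3/4+q/2)^2/\Gamma(5/4+q/2)$. By the product formula,
\[
|K|^2=\prod_{j\geq0}\frac{1+u/(5/2+2j)^2}{\big(1+u/(3/2+2j)^2\big)^2}\leq\frac{1+4u/25}{(1+4u/9)^2(1+4u/49)} .
\]
The polynomial $(1+u)(1+4u/9)^2(1+4u/49)$ exceeds $(1+4u/25)(1+16u/9)$ in every nonconstant coefficient. The linear coefficients are $1.970\ldots$ and $1.937\ldots$. Hence
\[
|\Xi(i\omega)|\leq1-c\min(\omega^2,1).
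\]
This persists for small $\kappa$, because $|\Xi(i\omega)|=|R_\kappa(i\omega)R_\kappa(-i\omega)|$ is even in $\omega$ and equals one at zero.

On $\re q=1/4$ we have $|\Xi|\lesssim\delta^{1/2}$. By the maximum principle $|\Xi|<1$ for $0<\re q\leq1/4$. Near zero $1-\Xi=(2\ell+O(1))q+O(\ell^2q^2)$. Finally, for $-\eta^4\leq\re q\leq0$ and $|\im q|\geq c\eta/2$ we have $|\Xi|\leq1-c'\eta^2+O(\eta^3)$.
\end{proof}

\subsection{Long-time behaviour}
The growing mode $e^sX$ is a shift of $\rho$, and we remove it at each step. Let $\Pi$ be the orthogonal projection of $\cK$ onto the complement of $\mathbb CX$, and let $\Phi$ be the time-one map of Eq.\ \eqref{eqn:model}. Put
\begin{equation}\label{eqn:nu}
\nu=-\frac{\delta K(1)}{\hat vM'(1)}=\frac{\delta\nu_0}{\hat v}\,(1+O(\eta)),
\end{equation}
where $\nu_0>0$ is an absolute constant.

\begin{lemma}\label{lem:seq}
There is an absolute $C_0$ such that the following holds with $Y=\lceil\ell^{2C_0+10}\rceil$. Suppose that $\|h_0\|\leq\delta\ell^{C_0+1}$ and
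\begin{equation}\label{eqn:rec}
h_{j+1}=\Pi\Phi(h_j)+O\big(\delta^c(\|h_j\|+\delta)\big)
\end{equation}
for $j<J$, where $J\leq Y$. Then $\|h_J\|\la\delta$. If $J=Y$, then $h_Y=z_0+i\kappa'\ln X+z_1X+h^\flat$, where $\kappa'$ is real, $|z_0|+|z_1|+|\kappa'|\la\delta$, $\|h^\flat\|\leq\delta\ell^{C_0}$, and
\begin{equation}\label{eqn:drift}
(\ell+O(1))\,\kappa'=Y\im\nu+O(\delta\ell^{2C_0+1}).
\end{equation}
\end{lemma}

\textit{Step 1.} We begin with explicit approximate solutions. Let $\xi=\ln E$ and $\cS h=(2\cA-1)h+\cB\bar h$. A direct computation gives
\[
\cS(z+z'\xi)=2\re z+2M'(0)z'+(K'(0)-\ell)\bar z'+2\xi\re z' .
\]
Thus
\begin{equation}\label{eqn:affine}
\cS(z+z'\xi)=\beta\in\mathbb C\quad\text{implies}\quad z'=i\kappa',\ \kappa'\in\mathbb R,\ \im\beta=(\ell+O(1))\kappa' .
\end{equation}
Also $\cS(i\xi^2)=2i(\ell+O(1))\xi+O(\ell^2)$. So there is a quadratic polynomial $Q$, with coefficients $\la\delta$, such that $\cS Q=\nu\xi$.

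Since $(2\cA-1)(X\xi)=2M'(1)X$, the function $h_p=Q(\xi)-\nu\hat vX\xi$ solves Eq.\ \eqref{eqn:model} up to a term
\begin{equation}\label{eqn:defect}
\hat vX\cB\bar F,\qquad\text{whose norm is }\lesssim\delta^{1/4}\|F\|_{\cZ_{-1/4}} .
\end{equation}
Here $F=Q\one_{X>1}+\nu\hat vX\xi\one_{X\leq1}$, so the error is $\la\delta^{5/4}$ for $s\leq Y$. In the variable $X$,
\begin{equation}\label{eqn:hp}
h_p(s)=h_p(0)+\big[Q(\ln X+s)-Q(\ln X)\big]-\nu\hat vsX .
\end{equation}
The bracket is affine in $\ln X$, and $\cS$ maps it to $\nu s$. In the same way, $e^sX$ solves the homogeneous equation with relative error $O(\delta^{1/4})$.

\textit{Step 2.} Next we construct an approximate solution of the homogeneous equation with arbitrary data $h^0$, $\|h^0\|\leq1$. Functions of $E$ and of $X$ are identified at $s=0$. Put $G_0=\cT(h^0\one_{E\leq1})$, which is $O(1)$ in $\cZ_\eta$. Choose $z=O(1)$ so that $k(s)=e^{s\cL}(h^0-G_0-zX)$ has no growing mode. By Lemma \ref{lem:local},
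\[
k=\beta(1-\hat vX)+\tilde k,\qquad \|\tilde k(s)\|_{\cK_{1/2}}\lesssim e^{-s/4}.
\]
At fixed $E$ we have $\partial_s\tilde k=\hat vX(2\cA-1)\tilde k$. Hence $\tilde k$ has a limit $\tilde k_\infty(E)$ as $s\to\infty$, and in the variable $X$
\begin{equation}\label{eqn:frozen}
\|(\tilde k_\infty-\tilde k(s))\one_{X\leq1}\|_{\cZ_{-1/2}}\lesssim e^{-s/4}.
\end{equation}
In particular $\tilde k_\infty$ has $L^2(dE/E)$ norm $O(E^{-1/4})$ on dyadic blocks with $E\geq1$. Put
\[
k_\infty=\beta+\tilde k_\infty,\qquad f=G_0+k_\infty-h^0\one_{E\leq1}.
\]
By Eq.\ \eqref{eqn:frozen} at $s=0$, the function $f-\beta\one_{E>1}$ is $O(1)$ in $\cZ_{-1/2}\cap\cZ_\eta$.

The equation $o=f+\cT o$ has the solution $o=(1-\cT^2)^{-1}(f+\cT f)$ in $\cZ_{-1/4}$, and $\cT o=O(\delta^{1/4})$ there. The Mellin transform $\int fE^{-q}dE/E$ is holomorphic for $-\eta<\re q<1/2$, except for the pole $\beta/q$. By Lemma \ref{lem:delay} we may move the contour from $\re q=1/4$ to $\re q=-\eta^4$, crossing a pole of order at most two. This gives
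\[
o=o_\infty+\tilde o,\qquad \|\tilde o\|_{\cZ_{\eta^4}}\la1,
\]
where $o_\infty$ is affine in $\xi$ with coefficients $\la1$. Comparing behaviours as $E\to\infty$ gives $o_\infty=\beta+\cT o_\infty$, that is, $\cS o_\infty=\beta$.

Now let $G=G_0+\cT o$. Then $G+k_\infty=h^0\one_{E\leq1}+o$, and so $G=\cT(G+k_\infty)$. Therefore $h=G(E)+k(s)$ solves the homogeneous equation up to the term \eqref{eqn:defect}, with $F=o\one_{X>1}+(k_\infty-k)\one_{X\leq1}$. This error is $\la\delta^{1/4}$ for $s\leq Y$. Initially $h=h^0-zX+O(\delta^{1/4})$. At later times
\begin{equation}\label{eqn:hom}
h(s)=o_\infty-\beta\hat vX+\big[h^0\one_{E\leq1}+\tilde o+\tilde k(s)-\tilde k_\infty\big],
\end{equation}
and the bracket has norm $\la e^{-\eta^4s}$.

\textit{Step 3.} Let $\mathcal U$ be the linear part of $\Pi\Phi$. By Step 1, $\mathcal U$ is $O(\delta^{1/4})$ on $\mathbb CX$. So the projections $\Pi h(j)$ of the function from Step 2 form an orbit of $\mathcal U$, up to errors $\la\delta^{1/4}$. As $h^0$ was arbitrary,
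\[
\|\mathcal U^j\|\leq\ell^C+Y\delta^{1/5}\max_{i<j}\|\mathcal U^i\|,
\]
and hence $\|\mathcal U^j\|\la1$ for $j\leq Y$. By induction, the errors in Eq.\ \eqref{eqn:rec} add up to $O(\delta^{1+c'})$. Thus $h_j=\Pi(h_p+h)(j)+O(\delta^{1+c'})$ for $j\geq1$, where $h$ is built from $h^0=h_0-h_p(0)$. The claim follows from Eqs.\ \eqref{eqn:affine}, \eqref{eqn:hp} and \eqref{eqn:hom}, with $h^\flat=h_p(0)+O(\delta^{1+c'})$. The bounds on $h_p(0)$ and $\beta$ do not involve $Y$, so $C_0$ can be chosen first. \qed

\section{Energy cascade}\label{sec:cascade}
\subsection{One step}
Let $A$ be a large absolute constant. It is chosen so that $d^Cb$ is negligible for $b\leq2d^{-A}$, for each of the finitely many losses $d^C$ that occur. These losses do not depend on $A$.

Let $a=e^{itH}\psi$ at multiples of $\pi/2$, interpolated linearly in between. By Lemma \ref{lem:av},
\begin{equation}\label{eqn:avg}
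\partial_ta=iN(a)+O(d^C\|a\|^5).
\end{equation}
This relation and our norms are invariant under $a_n\mapsto e^{i\theta\omega_n}a_n$. We use this freedom to make $\rho$ real at the start of each step.

We say that $a$ is \emph{prepared} at a scale $L\leq L_0$ if there is a function $g$ satisfying Eq.\ \eqref{eqn:cone} and
\[
b\leq2d^{-A},\qquad |\rho/L-1|\leq\delta^{4/5},\qquad \|a-g\|\leq\delta^{9/10}b,
\]
in the norm (a) with $\sigma=3L/4$. Its \emph{deviation} is $h=(a/g-1)\one_{X\leq\ell^2}$, regarded as a function of $X=LE$.

\begin{lemma}\label{lem:step}
If $a$ is prepared at the scale $L$, the solution continues for a time $\asymp\delta^{-1/2}b^{-2}$. After that time there is a new $\rho$ such that, at the scale $L/e$ and with the same $\lambda$ and $\kappa$, both $\|a-g\|/b$ and $|e\rho/L-1|$ are $O(\|h\|_{\cK}+\delta)$. The new deviation is given by Eq.\ \eqref{eqn:rec}.
\end{lemma}

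\textit{Step 1.} Let $\rho'=-v$, and stop at the multiple of $\pi/2$ at which $\re\rho$ is closest to $L/e$. We measure time in units of $L/\re v\asymp\delta^{-1/2}b^{-2}$. Let $\sigma$ decrease linearly from $\sigma_0\in\{L/2,3L/4\}$ to $3L/4e$. Then $\ln m$ decreases at a rate $\gtrsim\Upsilon-1$. For $w=a-g$, Eq.\ \eqref{eqn:avg} and Lemmas \ref{lem:N} and \ref{lem:g}(i) give, as long as $\|w\|\leq b$,
\[
\partial_t\|w\|^2\leq-c\|\Upsilon^{1/2}w\|^2+C\|w\|^2+C\|\Upsilon^{1/2}w\|(\|w\|+\delta b)\lesssim\|w\|^2+\delta^2b^2 .
\]
With $\sigma_0=3L/4$ we get $\|w\|\lesssim\delta^{9/10}b$ throughout the step. Consequently the part of $w$ in $LE\geq\ell^2$ is $O(e^{-c\ell^2}b)$ in the norm with $\sigma=\re\rho/2$. With $\sigma_0=L/2$ we then get $\|w\|\lesssim b(\|h\|_{\cK}+\delta)$, including at the final value of $\sigma$.

\textit{Step 2.} On $LE\leq3\ell^2$, the norm of $w/b$ with $\sigma=\re\rho/2$ is comparable to the norm of $w/g$ in $\cK$, with $X=E\re\rho$. On this range $w/g$ solves Eq.\ \eqref{eqn:model} with an error $O(\delta^c(\|h\|_{\cK}+\delta))$. Indeed, Lemma \ref{lem:g} gives the forcing and the linear terms. The nonlinear terms are $\la\delta^{9/5}$ by Lemma \ref{lem:N}. The tail of $w$ and the cutoff inside $\cB$ are negligible. In Eq.\ \eqref{eqn:model} higher frequencies do not influence this range, and the tail of $\Phi(h)$ is negligible. The step lasts $1+O(\delta^{4/5})$ in the variable $s$. So the deviation at its end is $\Phi(h)$, up to the stated error.

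\textit{Step 3.} Write $\Phi(h)=\Pi\Phi(h)+zX$, where $|z|\lesssim\|h\|_{\cK}+\delta$. Replace $g$ by $ge^{zX}$. This is a change of $\rho$ by $-zL/e$, and it changes $g$ by $O(|z|b)$ in norm. It subtracts $zX$ from the deviation, up to an error $\la\delta^{9/5}$. \qed

\subsection{Iteration}
Let $L=\rho=L_0$, $\lambda=1$ and $\kappa=-\pi\eta/2$. We define
\[
\mathcal O=\{f\in\Sigma:\ \|f-g\|<\delta L_0^{-1/2}\},
\]
in the norm (a) with $\sigma=3L_0/4$. This set is open. For small $L_0$ it contains $4\sum g(\omega_n)e_n$. If $f\in\mathcal O$ and $\ep$ is small, then $\ep f$ is prepared, with $\lambda=\ep$ and deviation $O(\delta)$.

By Lemmas \ref{lem:seq} and \ref{lem:step}, the solution stays prepared for $Y$ steps, unless $b$ reaches $d^{-A}$ first. After $Y$ steps we replace $g$ by $g\exp(z_0+i\kappa'\ln X+z_1X)$. This is a function of the same form, with $\kappa$ increased by $\kappa'$. It differs from $g$ by $\la\delta b$ in norm, and the new deviation is at most $2\delta\ell^{C_0}$.

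It remains to check condition \eqref{eqn:cone}. We have $\im(1/\hat v)=-\sin(\arg v)\cos(\arg v)$. So by Eqs.\ \eqref{eqn:nu} and \eqref{eqn:drift}, $\kappa'$ and $\kappa\ell+\pi/2$ have opposite signs whenever $|\kappa\ell+\pi/2|\geq\theta_0/2$. Since $|\kappa'|\la\delta$, condition \eqref{eqn:cone} is preserved. The procedure can therefore be repeated.

We obtain times $t_j$ at which the solution is prepared at the scales $L_j=e^{-j}L_0$, with
\begin{equation}\label{eqn:steps}
b_{j+1}^2/b_j^2\in[2,3],\qquad t_{j+1}-t_j\asymp\delta^{-1/2}b_j^{-2}.
\end{equation}
We stop at the first $J$ with $b_J\geq d^{-A}$. Note that $L_J\to0$ as $\ep\to0$. From now on $b=b_J$.

\subsection{Continuation past the singular time}
Put $\Lambda=1/L_J$ and $R=\ell^8/\Lambda$. Let $\chi$ be a smooth even cutoff with $0\leq\chi\leq1$, equal to one for $|E|\leq(1-d^{-2})\Lambda$ and to zero for $|E|\geq\Lambda$, and with $\|\hat\chi\|_{L^1}\leq d^C$. Let $U$ solve Eq.\ \eqref{eqn:chi} with $U(t_J)=\chi(H)\psi(t_J)$. We keep $\lambda$ and $\kappa$ fixed and let $\rho'=-v$. Then $\re\rho$ reaches $-R$ at a time $t_*$ with
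\begin{equation}\label{eqn:periods}
t_*-t_J\la d^{1/4}b^{-2}.
\end{equation}

\begin{lemma}\label{lem:cross}
For $t_J\leq t\leq t_*+10$ the spectrum of $e^{itH}U$ equals $g(1+h)$ on $E\leq\Lambda$, where $\|(E/\Lambda)^\eta h\|_{L^2(dE/E)}\leq\delta^{4/5}$.
\end{lemma}

\begin{proof}
Use the norm (b) with $\sigma=\re\rho$. The quantity to be estimated is then $n=\|gh\|/b$, and initially $n\lesssim\delta^{9/10}$. Put $X=RE\leq\ell^8$ and $s=-\re\rho/R\in[-1,2]$. By Lemmas \ref{lem:av}--\ref{lem:g},
\[
\partial_sh=\hat vX\big(\chi(2\cA h+\cB\bar h)-h\big)+F,\qquad \|gF\|/b\la\delta+\delta^cn+n^2 .
\]
Here $F$ includes $\hat vX(\chi-1)$, which is small because its support is thin.

Consider the $L^2(dX/X)$ norm with the weight $\min(X^\eta,X^{-p})$, where $p$ is a large absolute constant. On $\cZ_{1/2-p}$ the operators $\cA$ and $\cB$ have norms less than $1/10$. So the contribution of $h\one_{X>1}$ to the energy estimate is absorbed by the term $-\hat vXh$. The contribution of $h\one_{X\leq1}$ is controlled by the boundedness of $\cA$ and $\cB$ on $\cZ_\eta$. The linear evolution is therefore bounded in this norm, which is equivalent to $n$ up to powers of $\ell$. A continuity argument gives $n\la\delta^{9/10}$.
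\end{proof}

\section{Collapse}\label{sec:collapse}
\subsection{Universal bounds}
The attractive sign of the interaction enters through the next lemma. It uses a localised virial identity, in the spirit of \cite{Mer08}. The weight is singular, which gives the kinetic term a favourable sign as well.

\begin{lemma}\label{lem:univ}
If a solution of Eq.\ \eqref{eqn:SNH} in $\Sigma$ exists on $[t-1,t+1]$, then for $0<r_0\leq1/4$
\[
\int_{r_0}^{2r_0}|\psi(t)|^2dr\lesssim d^2r_0^{-3},\qquad \int_t^{t+r_0^2/d}\!\!\int_{r_0}^{2r_0}|\psi_r|^2dr\,dt\lesssim d\,r_0^{-3}.
\]
\end{lemma}

\begin{proof}
Rescale so that $r_0=1/4$. This changes only the positive coefficient of the harmonic potential. Let $\varphi=r^8(1-r)_+^{10}$ and $\varphi_1=r^5(1-r)_+^7$, and put
\[
I=-\int\varphi\im(\bar\psi\psi_r)\,dr,\qquad k=\int\frac\varphi r|\psi_r|^2dr,\qquad n=\int\varphi_1|\psi|^2dr .
\]
Integrating by parts and dropping the nonnegative contribution of the trap,
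\[
I'\geq\int\Big[2\Big(\frac{d-1}r\varphi-\varphi'\Big)|\psi_r|^2+\frac12\Big(\varphi'''-(d-1)\Big(\frac{\varphi'}r\Big)'\Big)|\psi|^2+\varphi V_r|\psi|^2\Big]dr .
\]
We have $r\varphi'\leq8\varphi$ and $|\psi|^2=V_{rr}+(d-1)V_r/r$. Hence
\[
\int\varphi V_r|\psi|^2dr\geq(d-5)\int\frac\varphi rV_r^2\,dr,\qquad
n=\int V_r\Big(\frac{d-1}r\varphi_1-\varphi_1'\Big)dr\lesssim d\Big(\int\frac\varphi rV_r^2\,dr\Big)^{1/2}.
\]
It follows that $I'\geq dk+cn^2/d-Cdn$. Also $I^2\leq kn$.

Divide $I$, $k$ and $n$ by $d^2$, and multiply time by $d$. Then
\[
I'\geq k+cn^2-C\geq c'|I|^{4/3}-C .
\]
A function obeying this for a unit time in both directions is $O(1)$. So $k+n^2$ has integral $O(1)$ over unit intervals, which is the second claim. In the same units, the derivative of a smoothly localised integral of $|\psi|^2$ over $[1/4,1/2]$ is $O(\sqrt{kn})$, by the continuity equation. This gives the first claim.
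\end{proof}

Suppose now, for a contradiction, that $\psi$ exists up to the time $t_*+20$. We rescale time and $\rho$ by $1/R$ and frequencies by $R$, and set
\[
y=\frac{r^2}{2dR},\qquad u=R\psi,\qquad \cD=\partial_y+\frac yD\partial_y^2 .
\]
We rescale $U$ in the same way and keep the other symbols. Now $\Lambda=\ell^8$, $|\lambda|=b\ell^{-4}$ and $\re\rho(t_*)=-1$. The period $\pi/2R$ tends to infinity as $\ep\to0$. The equations become
\[
(i\partial_t+\cD)u=(V_u+2dR^2y)u,\qquad V_u=\cD^{-1}|u|^2,\qquad
\cD^{-1}n=-\frac D{D-1}\int_0^\infty n(s)\min\big(1,(s/y)^{D-1}\big)ds .
\]
For small $\ep$ and $y,y_0\leq D$, Lemma \ref{lem:univ} and the conservation of mass give
\begin{equation}\label{eqn:univ}
\int_{y_0}^{2y_0}|u|^2dy\lesssim\frac1{y_0},\qquad \int_t^{t+y_0}\!\!\int_{y_0}^{2y_0}|u_y|^2dy\,dt\lesssim\frac1{y_0^2},\qquad |V_u|+2dR^2y\lesssim\frac1y .
\end{equation}

\subsection{A weighted inequality}
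We shall use twice the following estimate of Carleman type. For $\ell^2\leq\mu\leq\ell^7$ let $y_\mu=D/100\mu$, and define $\phi$ by
\[
\phi(1)=0,\qquad \phi'=\mu+\frac{\mu y}{1+y}+\frac{20\mu^2y}D .
\]
For $y\leq y_\mu$ we have $\mu\leq\phi'\leq2.2\mu$, and so $\phi\leq D/40$.

\begin{lemma}\label{lem:carl}
Let $w$ have compact support in $t$ and vanish for $y\leq1/4$. Suppose that $|(i\partial_t+\cD)w|\leq C|w|/y+|F|$ for $y\leq y_\mu$. Then $f=e^\phi w$ satisfies
\[
\iint_{y<y_\mu/2}\big(|f_y|^2+\phi''|f|^2\big)dy\,dt\lesssim\iint_{y<y_\mu}e^{2\phi}|F|^2dy\,dt+e^D\iint_{y_\mu/2<y<y_\mu}|w|^2dy\,dt .
\]
\end{lemma}

\begin{proof}
Let $\zeta$ decrease from one to zero on $[y_\mu/2,y_\mu]$, with $\zeta'^2/\zeta$ and $\zeta''$ bounded, and replace $f$ by $e^\phi\zeta w$. Then
\[
e^\phi(i\partial_t+\cD)(\zeta w)=if_t+\frac yDf_{yy}+\Big(1-\frac{2y\phi'}D\Big)f_y-Wf,\qquad W=\phi'-\frac yD(\phi'^2-\phi'').
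\]
Multiply by $\bar f_y$, integrate and take the real part. The term with $f_t$ drops out. The remaining terms on the right give at least $\frac12\iint(|f_y|^2+W'|f|^2)$. Since $\phi''=\mu(1+y)^{-2}+20\mu^2/D$, we have $W'\geq\phi''/2$. This absorbs the term $C|w|/y$.

On the left, the only commutator term involving $w_y$ is $2yD^{-1}e^\phi\zeta'w_y$. It equals $2yD^{-1}(\zeta'/\zeta)f_y+O(e^\phi|w|)$, and the first part has a favourable sign. The other commutator terms are $O(e^\phi|w|)$. All of them are supported in $y\geq y_\mu/2$.
\end{proof}

\subsection{Comparison with the truncated solution}
Let $w=u-U$. It satisfies
\begin{equation}\label{eqn:w}
(i\partial_t+\cD)w=(V_u+2dR^2y)w+(V_u-V_U)U+F_0,\qquad F_0=(1-\chi(H))(V_UU).
\end{equation}
Write $\|w\|_2^2=\int|w|^2y^{D-1}dy$ and $Z=(D/\Lambda)^{D/2}$. For a time $t_0$ let $\Theta(t)=(e^{-|t-t_0|/d}-e^{-d^2})_+$. We show in four steps that
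\begin{equation}\label{eqn:close}
\iint_{1+\ell^{-4}<y<D/200\ell^7}\Theta^2\big(|w|^2+|w_y|^2\big)dy\,dt\leq e^{-\ell^3}
\end{equation}
for every $t_0$ within one period of $t_*$.

\textit{Step 1.} We first estimate $U$ and $F_0$. By Duhamel's formula and Lemma \ref{lem:av}, $U(t)$ is $\chi(H)e^{-itH}$ applied to a superposition of the $G_x$. For $t\geq t_J$ the corresponding measures are dominated by one positive measure $\mu$, and
\[
\int e^{-\min(E_x,4\Lambda)}(1+E_x^{-1})\,d\mu\leq d^Cb .
\]
Indeed, the initial data contribute $o(1)$ by Eq.\ \eqref{eqn:band}. The $j$th step contributes $d^Cb_j$ by Eq.\ \eqref{eqn:steps}. The times after $t_J$ contribute $d^Cb$ by Eq.\ \eqref{eqn:periods} and Lemma \ref{lem:cross}, using the weight (b) with $\sigma=-1$.

Write $\chi(H)$ as an integral of time translations and use Eqs.\ \eqref{eqn:G1} and \eqref{eqn:G2}. This gives
\begin{equation}\label{eqn:Gamma}
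|U(t,y)|\leq\Gamma(t)\,e^{4\Lambda(1-y)_+},\qquad \sum_I\sup_I\Gamma\leq d^Cb,
\end{equation}
where $I$ runs over the unit intervals in a period. Equations \eqref{eqn:Gnorm} and \eqref{eqn:en}, with the bound on $\sup M$ in Lemma \ref{lem:av}, give
\begin{equation}\label{eqn:F0}
|F_0|\leq d^C\big(e^{-\Lambda(y-1)/2}+e^{-D/5}\big)\qquad\text{for }y\geq1 .
\end{equation}
We have $\|G_x\|_2^2=(2E_x)^{-D}\int s^{D-1}e^{-s}ds\leq(D/2E_x)^D$. Also, $\pi_n$ increases with $|x|$ as long as $E_x\leq\omega_n$. Comparing with $E_x=\Lambda/2$ we get $\|(1-\chi(H))G_x\|_2\leq Z$ for every $x$. Hence
\begin{equation}\label{eqn:source}
\|w(t_J)\|_2+\int\|F_0\|_2\,dt\leq e^{4\Lambda}Z .
\end{equation}

We also need $q(t)=D^{-1}\sup_{y\geq2}y|U|^2$. For $y\geq2$, Eq.\ \eqref{eqn:G2} gives $\sqrt y\,|G_x|\lesssim E_x^{-1/2}\gamma^2e^{-\min(E_x,4\Lambda)}$. By Eq.\ \eqref{eqn:band} and Young's inequality, one band $f$ of a free wave contributes at most $C\sqrt d\,\|e^{-E}f\|_{L^2(dE/E)}$ to the $L^2$ norm of $\sup_{y\geq2}\sqrt y\,|U|$ over a period. Summing over the bands costs a factor $\la d^{1/4}$. The Duhamel term contributes $d^Cb^3$. Thus $\int q\,dt\la d^{1/2}b^2$ over one period. By Eq.\ \eqref{eqn:periods}, over the whole interval
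\begin{equation}\label{eqn:q}
\int q\,dt\la d^{3/4}.
\end{equation}

Finally, as $R\to0$ the eigenfunctions with $E\leq\Lambda$ approach the solutions ${}_0F_1(;D;-DEy)$ of $\cD j=-Ej$, uniformly in $C^1[0,2]$. This Bessel function equals $\prod(1-Ey/X_i)$, where $X_i\gtrsim D$ and $\sum1/X_i=1$. So for small $\ep$, $\omega_n\leq\Lambda$ and $y\leq2$,
\begin{equation}\label{eqn:exp}
e_n=e^{-\omega_ny}\big(1+O(\Lambda^2/D)\big),\qquad |\partial_ye_n|\lesssim\Lambda e^{-\omega_ny}.
\end{equation}
In particular $|U_y|\la b$ for $1\leq y\leq2$.

\textit{Step 2.} We prove Eq.\ \eqref{eqn:close} assuming that $\|w\|_2\leq4e^dZ$ on the support of $\Theta$. Take $\mu=\ell^7$. Since $\Lambda/\mu=\ell$ is large, the assumption gives
\begin{equation}\label{eqn:far}
\int_{y_\mu/2}^\infty\big(y|w|^2+|w|\big)dy\leq e^{-10D}.
\end{equation}
Let $y_1=1+\ell^{-4}/10$. We apply Lemma \ref{lem:carl} to $\Theta w$ times a cutoff that rises from zero to one on $[1,y_1]$. The derivative of $\Theta$ is admissible, because $|\Theta'|\leq(\Theta+e^{-d^2})/d$. The cutoff contributes at most $d^Ce^{2\phi(y_1)}$ to the right side, by Eq.\ \eqref{eqn:univ}. The term $F_0$ contributes at most $d^C$, by Eq.\ \eqref{eqn:F0}.

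There remains $(V_u-V_U)U$. We have $e^{\phi(y)}\min(1,(s/y)^{D-1})\leq e^{\phi(s)}$ for $s,y\leq y_\mu$. Split the integral defining $V_u-V_U$ at $s=y_1$ and at $s=y_\mu/2$. By Eqs.\ \eqref{eqn:univ}, \eqref{eqn:Gamma} and \eqref{eqn:far},
\[
e^{\phi}|V_u-V_U|\lesssim d^Ce^{\phi(y_1)}+\|e^\phi w\|_{L^2(y_1,y_\mu/2)}\qquad\text{for }1\leq y\leq y_\mu .
\]
This is multiplied by $|U|\leq d^Cb$. Since $\phi''\geq1/D$, the last term is absorbed by the left side of Lemma \ref{lem:carl}. That side is therefore at most $d^Ce^{2\phi(y_1)}\leq d^Ce^{\ell^3/2}$. As $\phi\geq\ell^3$ for $y\geq1+\ell^{-4}$, Eq.\ \eqref{eqn:close} follows.

\textit{Step 3.} Let $n(t)^2=\int_2^\infty y|w|^2dy$. As long as $\|w\|_2\leq4e^dZ$, Eqs.\ \eqref{eqn:univ}, \eqref{eqn:Gamma} and \eqref{eqn:far} give $n\la1$. We claim that then
\begin{equation}\label{eqn:gron}
\partial_t\|w\|_2\lesssim(q+\Gamma n)\|w\|_2+\Gamma Z+\|F_0\|_2 .
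\end{equation}
The potential multiplying $w$ in Eq.\ \eqref{eqn:w} is real, so only $\|(V_u-V_U)U\|_2$ has to be estimated. For $y\leq2$ we have $|V_u-V_U|\leq e^{C\Lambda}/y$. This region contributes at most $\Gamma e^{C\Lambda}2^{D/2}\leq\Gamma Z$. For $y\geq2$ we split
\[
|u|^2-|U|^2=(|u|^2-|U|^2)\one_{y<2}+2\re(\bar Uw)\one_{y\geq2}+|w|^2\one_{y\geq2}.
\]
The potential of the first term is at most $e^{C\Lambda}(2/y)^{D-1}$, and it again contributes $\Gamma Z$. The second term contributes $Cq\|w\|_2$, since by Hardy's inequality $y^{-1/2}\cD^{-1}y^{-1/2}$ has norm $O(1/D)$. The potential of the third term is $O(y^{1-D}\|w\|_2^2)$ pointwise, and it is $O(n^2)$ in $L^1(dy)$. Its norm is therefore $O(n\|w\|_2)$. This proves Eq.\ \eqref{eqn:gron}.

\textit{Step 4.} Suppose that $\|w\|_2\leq e^dZ$ up to some time. Over one period $\int(q+\Gamma n)dt\leq d^Cb$. So by Eqs.\ \eqref{eqn:source} and \eqref{eqn:gron}, the bound $4e^dZ$ holds for two more periods. Step 2 then applies at all earlier times, except during the first period after $t_J$. With Eq.\ \eqref{eqn:far} it gives $\int_In^2dt\leq e^{-\ell^3/2}$ on unit intervals. There are at most $d^{2A+1}$ periods, so Eq.\ \eqref{eqn:Gamma} gives $\int\Gamma n\,dt\leq1$ and $\int\Gamma\,dt\leq e^\Lambda$. By Eq.\ \eqref{eqn:q} and Gr\"onwall's inequality, $\|w\|_2\leq e^{d/2}Z$. This improves the assumption, which therefore persists until two periods after $t_*$. Equation \eqref{eqn:close} is proved.

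\subsection{End of the proof}
Choose $t_0$ within one period of $t_*$ so that the phases $e^{-i\omega_nt_0}$ compensate $\im\rho$. By Lemmas \ref{lem:av} and \ref{lem:cross}, near $t_0$ the function $U$ is a free wave with spectrum $\lambda E^{1/2+i\kappa}e^{E}(1+h)$, up to a constant phase and an error of norm $d^Cb^3$. For $1\leq y\leq2$, Eq.\ \eqref{eqn:exp} and Parseval's identity show that $h$ and this error contribute less than $|\lambda|$ in $L^2(\Theta^2dt)$. For $|t-t_0|\leq1$ the main part is a Riemann sum for
\[
\lambda\int_0^\Lambda E^{1/2+i\kappa}e^{-E(y-1+i(t-t_0))}\big(1+O(\Lambda^2/D)\big)dE .
\]
At $y=1+\ell^{-4}$ and $|t-t_0|\leq\ell^{-4}$ its modulus is $\asymp|\lambda|\ell^6$. For the upper bound we use Parseval's identity again. Equation \eqref{eqn:close} transfers these estimates from $U$ to $u$:
\begin{align}
\int\Theta^2|u|^2dt&\gtrsim|\lambda|^2\ell^8&&\text{at }y=1+\ell^{-4},\label{eqn:low}\\
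\iint\Theta^2\big(|u|^2+\Lambda^{-2}|u_y|^2\big)dy\,dt&\lesssim|\lambda|^2\ell^2&&\text{over }1+\ell^{-2}\leq y\leq1+2\ell^{-2}.\label{eqn:up}
\end{align}

Such rapid inward growth is incompatible with Eq.\ \eqref{eqn:univ}. Apply Lemma \ref{lem:carl} with $\mu=\ell^2$ to $\Theta u$ times a cutoff supported in $[1/4,1+2\ell^{-2}]$ and equal to one on $[1/2,1+\ell^{-2}]$. By Eq.\ \eqref{eqn:univ}, the inner edge of the cutoff contributes $d^Ce^{-\ell^2}$. At the outer edge $\phi=O(1)$, and by Eq.\ \eqref{eqn:up} the contribution is $O(|\lambda|^2\ell^6)$. The left side of the lemma controls $\int|f|^2dt$ at $y=1+\ell^{-4}$. So Eq.\ \eqref{eqn:low} gives
\[
|\lambda|^2\ell^8\lesssim|\lambda|^2\ell^6+d^Ce^{-\ell^2}.
\]
Since $|\lambda|\geq d^{-A-1}$, this is false for large $d$. Returning to the original units, we conclude that $T_\ep\leq t_*+20$. By the continuation criterion, $\psi$ is unbounded as $t\to T_\ep$.

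It remains to identify the limit of $\ep^2T_\ep$. By Eqs.\ \eqref{eqn:steps} and \eqref{eqn:periods}, for each fixed $j$ and small $\ep$,
\[
0<\ep^2(T_\ep-t_j)\leq C_d\,2^{-j}.
\]
Every sequence $\ep\to0$ has a subsequence along which $\ep^2t_j\to\tau_j$ for all $j$. The $\tau_j$ increase to a finite limit. Up to the time $t_j$, the function $a/\ep$ is bounded in $\Sigma$ uniformly in $\ep$. By Eq.\ \eqref{eqn:avg} and Gr\"onwall's inequality it converges, in the variable $\tau=\ep^2t$, to the solution of Eq.\ \eqref{eqn:res} with data $f$. That solution therefore exists on $[0,\tau_j]$. Its norm in $\Sigma$ at $\tau_j$ is $\gtrsim_d\liminf b_j/\ep\gtrsim2^{j/2}$. Hence $\tau_*=\lim\tau_j<\infty$ and $\ep^2T_\ep\to\tau_*$. The Theorem is proved. \qed

\section{Summary}\label{sec:summary}
In all sufficiently high dimensions, an open set of profiles leads to collapse of the SNH system at every small amplitude. The time of collapse is determined to leading order by a singularity of the resonant system. The singularity is produced by a stable cascade whose spectrum stays close to $E^{1/2+i\kappa}e^{-\rho E}$. The conclusion cannot extend to all small data, because the ground states bifurcating from zero \cite{Fic21} exist for all time.

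Two questions remain open. The first is whether small data collapse in all dimensions $d\geq7$. Our description of the cascade relies on large $d$ and does not reach the lowest supercritical dimensions. The second concerns the form of the singularity. The final step of our proof is by contradiction, so it gives neither the rate of blow-up nor its profile.

\end{document}
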